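\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,parskip}
\usepackage[T1]{fontenc}
\usepackage[textheight=23cm,textwidth=16.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{The Diederich--Forn\ae ss theorem for domains\\ with continuous boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every bounded pseudoconvex domain with continuous boundary has a bounded plurisubharmonic exhaustion function. No modulus of continuity is assumed. The proof also yields the optimal range of local exponents for H\"older and Lipschitz boundaries. We then show that an exhaustion without an exponent is a strictly weaker tool. For $n\geq3$ there is a bounded hyperconvex domain in $\C^n$ whose pluricomplex Green function does not tend to zero as the pole tends to the boundary. Finally, we prove that tautness and hyperconvexity are equivalent for pseudoconvex families of simply connected plane domains with a common point, over a hyperconvex base.
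\end{abstract}

\section{Introduction}

Much of the function theory of a weakly pseudoconvex domain rests on the existence of a bounded plurisubharmonic exhaustion function. A domain that has one is called \emph{hyperconvex}. In 1977, Diederich--Forn\ae ss \cite{DF} proved that a bounded pseudoconvex domain with $C^2$ boundary has such a function, comparable to $-\delta^\eta$ for some $\eta>0$. Here $\delta$ is the distance to the boundary. The supremum of the possible exponents, now called the Diederich--Forn\ae ss index, gives Sobolev estimates for the Bergman projection; see Berndtsson--Charpentier \cite{BC} and Liu--Straube \cite{LS}. Liu computed the index of the worm domains in \cite{Li1}, and in \cite{Li2} he found geometric conditions under which it equals one. His analysis uses three derivatives of the boundary.

It is an old question how much regularity the theorem itself needs. The Hartogs triangle shows that some hypothesis is necessary. Hyperconvexity was proved for $C^1$ boundaries by Kerzman--Rosay \cite{KR} in 1981 and for Lipschitz boundaries by Demailly \cite{De} in 1987. Harrington \cite{Ha} obtained a positive exponent in the Lipschitz case. Avelin--Hed--Persson \cite{AHP} treated log-Lipschitz boundaries, and Chen \cite{Ch} treated H\"older boundaries in 2021. These arguments compare the domain with its translates and depend on a quantitative modulus of continuity. To our knowledge, the case of a merely continuous boundary has remained open.

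Our main result, Theorem \ref{main}, settles it: \emph{every relatively compact pseudoconvex domain with continuous boundary in a Stein manifold is hyperconvex.} The construction is quantitative. Near a boundary point where the boundary is H\"older of order $\alpha$, we obtain every exponent below $\alpha/2$. Where it is Lipschitz with constant $L$, we obtain every exponent below $\pi/(\pi+2\arctan L)$. Both thresholds are optimal (Theorem \ref{exponents}). We also obtain a sufficient condition for index one that needs only a $C^1$ boundary (Corollary \ref{field}).

The idea comes from one variable. Suppose that a ray in the positive real direction starts at $w$ and stays in a plane domain. Then $(w-a)^\eta$ has a distinguished branch for every $a$ in the complement, and its real part is positive when $\eta<1/2$. Barriers built from such branches go back to Lebesgue, and the exponent $1/2$ is the one in Beurling's estimate. We take the maximum of $-\Re(w-a)^\eta$ over all points $a$ of the complement on a complex line. By a theorem of S\l odkowski \cite{Sl}, this maximum is plurisubharmonic in all the variables.

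For continuous boundaries a positive exponent need not exist, so it matters what hyperconvexity gives by itself. A well-known test is whether the pluricomplex Green function $G_\Omega(\cdot,p)$ tends to zero locally uniformly as $p\to\partial\Omega$; see Coman \cite{Co} and B\l ocki--Pflug \cite{BP}. This holds when the index is positive, by Herbort \cite{He} and B\l ocki \cite{Bl2}. On every bounded hyperconvex domain there is convergence in $L^q$ for $q<\infty$ \cite{BP}. Theorem \ref{green} answers the general question in the negative for $n\geq3$: even pointwise convergence can fail.

Our last result shows that the mechanism behind Theorem \ref{main} is topological. For a bounded pseudoconvex family of simply connected plane domains containing the origin, over a hyperconvex base, tautness implies hyperconvexity (Theorem \ref{taut}). The slices need not have any boundary regularity.

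Two questions are not settled here. Our exponents for H\"older boundaries are local, and we do not know whether a global power bound always exists. We also do not know whether Theorem \ref{green} holds in $\C^2$.

Section \ref{prelim} contains the definitions and two known lemmas. Section \ref{local} proves the main theorem and the sharp exponents. Section \ref{secgreen} concerns the Green function, and Section \ref{slices} treats simply connected slices.

\section{Preliminaries}\label{prelim}

We write $\Delta$ for the unit disc. A domain in a complex manifold is called pseudoconvex if it is locally pseudoconvex at each boundary point.

\begin{definition}
Let $\Omega$ be a relatively compact domain in a complex manifold.
\begin{enumerate}
\item $\Omega$ is \emph{hyperconvex} if there is a plurisubharmonic function $\rho:\Omega\to[-1,0)$ that tends to $0$ at $\partial\Omega$.
\item A \emph{local exhaustion} at $p\in\partial\Omega$ is a negative plurisubharmonic function on $\Omega\cap U$, for some neighborhood $U$ of $p$, that tends to $0$ at every point of $\partial\Omega\cap U$.
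\item $\Omega$ has \emph{continuous boundary} if each boundary point is the origin of holomorphic coordinates $(z,w)\in\C^{n-1}\times\C$, $w=x+iy$, in which $\Omega$ is locally given by
\begin{equation}\label{graph}
x>g(z,y),\qquad g\text{ continuous}.
\end{equation}
\end{enumerate}
\end{definition}

In $\C^n$, condition (3) includes the usual notion of $C^0$ boundary, since any real direction is the $x$-axis of a unitary coordinate system. For bounded domains in $\C^n$, the function in (1) can always be replaced by a smooth strictly plurisubharmonic one; see \cite{KR} and \cite{Bl1}. As smooth defining functions may be unavailable, the \emph{index} of $\Omega\subset\C^n$ will mean the supremum of the $\eta\in(0,1)$ for which some plurisubharmonic function is comparable to $-\delta^\eta$ on $\Omega$.

The first lemma is a local form of S\l odkowski's theorem on analytic multifunctions \cite{Sl}, which grew out of work of Hartogs and Oka. We include a proof of the form we use.

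\begin{lemma}[\cite{Sl}]\label{max}
Let $V\subset\C^N$ be open and let $W\subset\C$ be a closed disc. Let $K$ be a closed subset of $V\times W$ with nonempty fibers $K_p$, $p\in V$. Assume that the complement of $K$ is locally pseudoconvex at each point of $K$ in the interior of $V\times W$. Let $\phi$ be real valued and plurisubharmonic near $K$, and put
\[\Phi(p)=\max_{a\in K_p}\phi(p,a).\]
If this maximum is never attained at a point of $\partial W$, then $\Phi$ is plurisubharmonic on $V$.
\end{lemma}

\begin{proof}
The projection $K\to V$ is proper, so $\Phi$ is upper semicontinuous. Restricting to a complex line, we may assume $N=1$. Suppose $\Phi$ is not subharmonic. Then there are a disc $D\Subset V$ and a harmonic polynomial $h$ such that $\Phi-h\leq0$ on $\partial D$, while $\Phi-h>0$ somewhere in $D$.

Put $S=K\cap(\overline D\times W)$. The maximum of $\phi-h$ on $S$ is strictly larger than its maximum on $S\cap\partial(D\times W)$. This remains true after we regularize $\phi$ by convolution and add a small multiple of $|p|^2+|a|^2$. Hence a smooth strictly plurisubharmonic function has a local maximum along $K$ at a point $q\in K$ in the interior of $V\times W$.

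Let $P$ be the Levi polynomial of this function at $q$, with $P(q)=0$. By Taylor's formula,
\[\Re P(\xi)\leq-c|\xi-q|^2\qquad(\xi\in K\cap\overline B)\]
for some $c>0$ and a small ball $B$ centered at $q$. We take $B$ so small that $G=B'\setminus K$ is pseudoconvex for a larger concentric ball $B'$. If $P\equiv0$, then $q$ is isolated in $K$, which is impossible in $\C^2$.

Otherwise, for small $t>0$ the curves $\{P=t\}\cap\overline B$ lie in $G$ and contain points tending to $q$ as $t\to0$. Their boundaries lie in $\{\Re P\geq0\}\cap\partial B$, a compact subset of $G$. This contradicts the maximum principle for $-\log\dist(\cdot,\partial G)$ on these curves.
\end{proof}

The second lemma is the localization principle of Kerzman--Rosay. The proof follows \cite{KR} and \cite{De}.

\begin{lemma}[\cite{KR}]\label{patch}
A relatively compact domain $\Omega$ in a Stein manifold is hyperconvex if it has a local exhaustion at every boundary point.
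\end{lemma}

\begin{proof}
Choose finitely many open sets $U_j''\Subset U_j'\Subset U_j$ such that $U''=\bigcup U_j''$ contains $\partial\Omega$ and each $\Omega\cap U_j$ carries a local exhaustion $u_j\geq-1$. Along a sequence in $\Omega\cap\overline{U_j'}$, we have $u_j\to0$ exactly when the sequence leaves every compact subset of $\Omega$. We can therefore choose $-1=s_0<s_1<\dots<0$ with $s_{i+1}\geq s_i/2$ such that, on all overlaps $\Omega\cap\overline{U_j'}\cap\overline{U_k'}$,
\[u_j\leq s_i\quad\Longrightarrow\quad u_k\leq s_{i+1}.\]
Let $\tau$ be the piecewise linear function with $\tau(s_i)=i$, extended linearly to the left of $s_0$. It is increasing and convex, and $|\tau(u_j)-\tau(u_k)|\leq2$ on the overlaps. By convexity, $|\tau(u_j-\epsilon)-\tau(u_k-\epsilon)|\leq2$ there for every $\epsilon>0$.

Take $\chi_j\in C_c^\infty(U_j')$ with $0\leq\chi_j\leq3$ and $\chi_j=3$ on $U_j''$. Take a smooth function $\varphi$ on the manifold such that every $\varphi+\chi_j$ is plurisubharmonic. On $\Omega\cap U''$ put
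\[\psi_\epsilon(p)=\varphi(p)+\max_{j:\,p\in U_j'}\big(\tau(u_j(p)-\epsilon)+\chi_j(p)\big).\]
The $j$th term does not realize the maximum near $\partial U_j'$, so $\psi_\epsilon$ is plurisubharmonic. Near the compact set $\Omega\cap\partial U''$ it is bounded above by a constant $A$ independent of $\epsilon$. We replace it by $\max(\psi_\epsilon,A)$ and extend it by $A$ to $\Omega$.

Put $T=\tau(-\epsilon)$, which tends to $\infty$ as $\epsilon\to0$. For small $\epsilon$ and a fixed constant $C$, we have $\psi_\epsilon\leq T+C$ on $\Omega$ and $\liminf\psi_\epsilon\geq T-C$ at $\partial\Omega$. On a fixed ball $E\Subset\Omega$, the functions $\psi_\epsilon$ are uniformly bounded above. Thus, for all sufficiently small $\epsilon$, the function $v_\epsilon=(\psi_\epsilon-T-C)/T$ satisfies
\[v_\epsilon\leq0,\qquad v_\epsilon\leq-\tfrac12\text{ on }E,\qquad\liminf_{p\to\partial\Omega}v_\epsilon(p)\geq-2C/T.\]
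The upper semicontinuous regularization of $\max(-1,\sup_\epsilon v_\epsilon)$ is plurisubharmonic and tends to $0$ at $\partial\Omega$. It is negative by the maximum principle.
\end{proof}

\section{Local analysis on the index of a continuous boundary}\label{local}

For $0\leq\theta<\pi/2$, put
\[\Gamma_\theta=\{se^{it}:s\geq0,\ |t|\leq\theta\},\qquad\eta_\theta=\frac{\pi}{2(\pi-\theta)}.\]
In particular, $\Gamma_0$ is a ray and $\eta_0=1/2$. Oka's lemma says that $-\log d$ is plurisubharmonic when $d$ is the radius of the largest disc of a holomorphic family that fits in a pseudoconvex domain. The next lemma shows that if one radius of each disc can be prolonged inside the domain, then $-d^\eta$ is plurisubharmonic up to a bounded factor.

\begin{lemma}\label{key}
Let $\Omega$ be a pseudoconvex domain in a complex manifold $M$, let $V\subset\Omega$ be open, and let $W=\{|\zeta|\leq r\}$. Let $F$ be a holomorphic map from a neighborhood of $V\times W$ to $M$ with
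\[F(p,0)=p,\qquad F\big(V\times(W\cap\Gamma_\theta)\big)\subset\Omega.\]
Put $d(p)=\inf\{|\zeta|:\zeta\in W,\ F(p,\zeta)\notin\Omega\}$. Let $0<\eta<\eta_\theta$ and $c=\cos(\eta(\pi-\theta))>0$, and assume $d^\eta<cr^\eta$ on $V$. Then there is a plurisubharmonic function $u$ on $V$ with
\begin{equation}\label{twosided}
-d^\eta\leq u\leq-c\,d^\eta<0.
\end{equation}
\end{lemma}

\begin{proof}
Let $K=\{(p,\zeta)\in V\times W:F(p,\zeta)\notin\Omega\}$. This set is closed, and its fibers are nonempty because $d<r$. Its complement is locally pseudoconvex, being the preimage of $\Omega$ under a holomorphic map.

If $(p,\zeta)\in K$, then $\zeta\notin\Gamma_\theta$. This means that $\zeta\neq0$ and $|\arg(-\zeta)|<\pi-\theta$. With the principal branch of the power, the function
\[\phi(p,\zeta)=-\Re(-\zeta)^\eta\]
is therefore pluriharmonic near $K$, and
\[-|\zeta|^\eta\leq\phi(p,\zeta)\leq-c|\zeta|^\eta\qquad\text{on }K.\]
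Define $u(p)=\max_{\zeta\in K_p}\phi(p,\zeta)$. The smallest modulus of a point of $K_p$ is $d(p)>0$, so \eqref{twosided} holds.

At a point of $K_p\cap\partial W$ we have $\phi\leq-cr^\eta<-d(p)^\eta\leq u(p)$. Thus the maximum is not attained on $\partial W$. Plurisubharmonicity is a local property, so Lemma \ref{max} applies and finishes the proof.
\end{proof}

\begin{theorem}\label{main}
Every relatively compact pseudoconvex domain with continuous boundary in a Stein manifold is hyperconvex. In particular, this holds for every bounded pseudoconvex domain in $\C^n$ with $C^0$ boundary.
\end{theorem}

\begin{proof}
Fix a boundary point and coordinates as in \eqref{graph}. Put $F((z,w),\zeta)=(z,w+\zeta)$. Choose $r>0$ and a neighborhood $U$ of the origin such that $F(U\times W)$ is relatively compact in the region where \eqref{graph} describes $\Omega$.

Adding a nonnegative real number to $w$ preserves \eqref{graph}. So the inclusion required in Lemma \ref{key} holds with $V=\Omega\cap U$ and $\theta=0$. Subtracting $x-g(z,y)$ from $w$ gives a boundary point. Hence, when $U$ is small,
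\begin{equation}\label{depth}
0<d(z,w)\leq x-g(z,y).
\end{equation}
Fix $\eta\in(0,1/2)$. Since $g$ is continuous, we can shrink $U$ so that $d^\eta<cr^\eta$ on $V$. By \eqref{twosided} and \eqref{depth}, the function $u$ of Lemma \ref{key} is negative and tends to $0$ at each point of $\partial\Omega\cap U$. It is thus a local exhaustion, and Lemma \ref{patch} applies.
\end{proof}

\begin{remark}
The standard consequences of hyperconvexity now hold under the same hypothesis. For instance, a bounded pseudoconvex domain in $\C^n$ with continuous boundary is taut \cite{KR}. Its Green function with a fixed pole tends to zero at the boundary \cite{De}. Every holomorphic fiber bundle with this fiber and a Stein base is Stein \cite{St}.
\end{remark}

We next determine the exponents. Distances are measured in the coordinates of \eqref{graph}.

\begin{theorem}\label{exponents}
Let $\Omega$ be pseudoconvex and given by \eqref{graph} near the origin.
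\begin{enumerate}
\item If $g$ is H\"older of order $\alpha\in(0,1]$ and $0<\eta<\alpha/2$, there is a local exhaustion $u$ at the origin with $-u\leq C\delta^\eta$.
\item If $g$ is Lipschitz with constant $L>0$ and $0<\eta<\pi/(\pi+2\arctan L)$, there is a local exhaustion $u$ at the origin with $C^{-1}\delta^\eta\leq-u\leq C\delta^\eta$. In particular, every $\eta<1$ occurs near each point of a $C^1$ boundary.
\end{enumerate}
For $n\geq2$, neither threshold can be increased, and for continuous $g$ there may be no local exhaustion with $-u\leq C\delta^\eta$ for any $\eta>0$.
\end{theorem}

\begin{proof}
In case (1), comparison with a nearest boundary point gives $x-g(z,y)\leq C\delta^\alpha$. We use \eqref{depth} and Lemma \ref{key} with exponent $\eta/\alpha<1/2$.

In case (2), choose $\theta$ with $\cot\theta=L$. Adding a small $\zeta\in\Gamma_\theta$ to $w$ preserves \eqref{graph}, and $\delta\leq d\leq C\delta$. Since $\eta_\theta=\pi/(\pi+2\arctan L)$, Lemma \ref{key} gives the assertion. At a point of a $C^1$ boundary we can choose coordinates in which $L$ is as small as we like on a small neighborhood.

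For optimality, fix $0<\theta<\pi/2$. Near the origin consider
\[\Omega_\kappa=\{(z,w):\dist(w,-\Gamma_\theta)>\kappa(|z|)\},\]
where $\kappa(s)$ is $0$, $s^\alpha$, or $1/\log(1/s)$. These domains are pseudoconvex. This is clear for $\kappa=0$. In the other two cases it follows because $\log\kappa(|z|)$ and $-\log\dist(w,-\Gamma_\theta)$ are plurisubharmonic on $\{w\notin-\Gamma_\theta\}$ for small $z$.

The closed $s$-neighborhood of $-\Gamma_\theta$ has the form $\{x\leq H(s,y)\}$, where $H$ is Lipschitz in both variables and $H(0,y)=-|y|\cot\theta$. Thus $\Omega_\kappa$ has the form \eqref{graph} with $g=H(\kappa(|z|),y)$. In the three cases, $g$ is respectively Lipschitz with constant $\cot\theta$, H\"older of order $\alpha$, and continuous.

The slice $z=0$ is the sector $|\arg w|<\pi-\theta$, which $w\mapsto w^{\eta_\theta}$ maps onto a half-plane. By the Hopf lemma, every local exhaustion satisfies
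\[-u(0,t)\geq c_u\,t^{\eta_\theta}\]
for some $c_u>0$ and all small $t>0$. In the three cases, $\delta(0,t)$ is at most $t$, $t^{1/\alpha}$, and $e^{-1/t}$. A bound $-u\leq C\delta^\eta$ therefore forces $\eta\leq\eta_\theta$, $\eta\leq\alpha\eta_\theta$, and $\eta\leq0$, respectively. In the second case we let $\theta\to0$.
\end{proof}

When a single holomorphic vector field can be used along the whole boundary, no patching is needed and the exponent becomes global.

\begin{corollary}\label{field}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with a $C^1$ defining function $\varrho$. Let $X$ be a holomorphic vector field near $\partial\Omega$ such that $X\varrho\neq0$ and $|\arg(-X\varrho)|\leq\gamma<\pi/2$ on $\partial\Omega$. Then the index of $\Omega$ is at least $\pi/(\pi+2\gamma)$. If such fields exist for every $\gamma>0$, the index is one.
\end{corollary}

\begin{proof}
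Let $F(p,\zeta)$ be the flow of $X$ in complex time. Uniformly near $\partial\Omega$,
\[\varrho(F(p,\zeta))=\varrho(p)+2\Re(\zeta\,X\varrho(p))+o(|\zeta|).\]
Fix $0\leq\theta<\pi/2-\gamma$ and $\eta<\eta_\theta$. For small $r$, and then small $\delta_0$, this expansion gives the hypotheses of Lemma \ref{key} on $V=\{p\in\Omega:\delta(p)<\delta_0\}$. It also shows that $d$ is comparable to $\delta$ there. For small $\epsilon>0$, the function $\max(u,-\epsilon)$ extends by $-\epsilon$ to a plurisubharmonic function on $\Omega$ comparable to $-\delta^\eta$. Now let $\theta\to\pi/2-\gamma$.
\end{proof}

If $2\gamma$ is taken to be the total winding $2\beta-\pi$ of the $\beta$-worm, the expression $\pi/(\pi+2\gamma)$ becomes $\pi/(2\beta)$, the index found in \cite{Li1}.

\section{The Green function on a domain without an exponent}\label{secgreen}

For a bounded domain $\Omega\subset\C^n$ and $p\in\Omega$, the Green function $G_\Omega(\cdot,p)$ is the largest negative plurisubharmonic function that is at most $\log|\cdot-p|+O(1)$ near $p$. Suppose $f:\Delta\to\Omega$ is holomorphic and takes the value $p$ at distinct points $\zeta_1,\dots,\zeta_m$. Comparing $G_\Omega(f(\cdot),p)$ with the logarithm of the modulus of a Blaschke product gives
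\begin{equation}\label{discs}
G_\Omega(f(0),p)\leq\sum_{j=1}^m\log|\zeta_j|.
\end{equation}
This is the elementary half of Poletsky's disc formula. We will use discs that pass through the pole $m$ times, each time at distance about $1/m$ from the unit circle. The sum in \eqref{discs} then stays away from zero, although a bounded exhaustion function can be small at each $\zeta_j$.

\begin{theorem}\label{green}
For every $n\geq3$ there are a bounded hyperconvex domain $\Omega\subset\C^n$ containing the origin and points $p_m\in\Omega$ converging to a point of $\partial\Omega$ such that
\[G_\Omega(0,p_m)\leq-\log2\qquad\text{for all }m\geq2.\]
\end{theorem}

\begin{proof}
It suffices to treat $n=3$, since we can then take the product with a polydisc and use the same discs in \eqref{discs}. Let $P=\{|z|<1,\ |w|<2,\ |t|<1\}\subset\C^3$. For $m\geq2$ define
\[f_m(\zeta)=\Big(\zeta^m,\ \zeta\big(\zeta^m-\tfrac12\big),\ \tfrac1m\zeta^m\Big),\qquad h_m=\Big(w^m-z\big(z-\tfrac12\big)^m,\ t-\tfrac zm\Big).\]
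The zero set of $h_m$ in $\overline P$ is $C_m=f_m(\overline\Delta)$. On $C_m$ we have $|w|=|z|^{1/m}|z-\frac12|$.

\emph{Construction of the domain.} Choose a relatively open neighborhood $N_m$ of $C_m$ in $\overline P$ with the following properties:
\begin{enumerate}
\item[(a)] $N_m$ lies within distance $1/m$ of $C_m$;
\item[(b)] $|t/z-1/m|<1/(4m^2)$ on $N_m\cap\{|z|\geq\frac14\}$;
\item[(c)] $|w|<|z-\frac12|$ on $N_m\cap\{|z|\leq\frac13\}$.
\end{enumerate}
By (b), the sets $N_m\cap\{|z|\geq\frac14\}$ are pairwise disjoint and do not meet $\{t=0\}$. Choose $A_m>\max_{\overline P}|h_m|$. Then choose $\epsilon_m>0$ so small that $v_m=\epsilon_m\log(|h_m|/A_m)$ is at least $-2^{-m}$ on $\overline P\setminus N_m$. The function
\[v=32|z|^2-1+\sum_{m\geq2}v_m\]
is plurisubharmonic on $P$, because its terms $v_m$ are negative and plurisubharmonic. It equals $-\infty$ on each $C_m$ and is negative on $\{z=0\}$. Outside $\bigcup N_m$ we have $v\geq32|z|^2-\frac32$. Hence
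\begin{equation}\label{thin}
\{v<0\}\cap\{|z|\geq\tfrac14\}\subset\bigcup_mN_m.
\end{equation}
By (a), the sets $N_m$ can accumulate only on
\[Z=\{t=0\}\cap\big(\{z=0\}\cup\{|w|=|z-\tfrac12|\}\big).\]
Off $Z$, the tails of the series thus tend to zero locally uniformly. So $e^v$ is continuous on $\overline P\setminus Z$.

Let $\Omega$ be the component containing the origin of the open set
\[\Omega'=\{p\in P:v(p)<0\}\setminus\{|z|\leq\tfrac13,\ |w|\geq|z-\tfrac12|\}.\]
It contains every disc $f_m(\Delta)$. Note that $\partial\Omega\cap\Omega'=\emptyset$.

\emph{Hyperconvexity.} By Lemma \ref{patch}, it is enough to give local exhaustions on the two regions $\{|z|<\frac13\}$ and $\{|z|>\frac14\}$.

On $\Omega\cap\{|z|<\frac13\}$ use the negative plurisubharmonic function
\[u_1=\max\Big(v,\ \log\frac{|w|}{|z-\frac12|},\ \log|t|\Big).\]
Let $q=(z,w,t)\in\partial\Omega$ with $|z|<\frac13$. If $|w|=|z-\frac12|$ or $|t|=1$, then $u_1\to0$ at $q$. Otherwise $q\in P$, and $q\notin\Omega'$ implies $v(q)\geq0$. Then $z\neq0$, so $q\notin Z$. By continuity of $v$ at $q$, we again have $u_1\to0$.

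By \eqref{thin}, the set $\Omega\cap\{|z|>\frac14\}$ is the disjoint union of its open intersections with the sets $N_m$. On the $m$th piece put
\[u_2=\max\Big(v,\ \log|z|,\ \log\frac{|w|}2,\ \log|t|,\ -\frac1m\Big).\]
This function is negative and plurisubharmonic. Let $q_k\in\Omega\cap N_{m_k}$ converge to a point $q\in\partial\Omega$ with $|z|>\frac14$. If $m_k\to\infty$ or $q\in\partial P$, then $u_2(q_k)\to0$.

After passing to subsequences, the remaining case is that $m_k$ is constant and $q\in P$. Then $q\notin Z$ by (b). If $v(q)$ were negative, \eqref{thin} and (c) would give $q\in\Omega'$. Thus $v(q)\geq0$, and continuity gives $u_2(q_k)\to0$. This proves that $\Omega$ is hyperconvex.

\emph{The Green function.} Put $p_m=(\frac12,0,\frac1{2m})\in\Omega$. These points converge to $(\frac12,0,0)$, which is outside $\Omega$ by \eqref{thin} and (b). We have $f_m(0)=0$, and $f_m(\zeta)=p_m$ at the $m$ roots of $\zeta^m=\frac12$. The product of their moduli is $\frac12$, so \eqref{discs} gives $G_\Omega(0,p_m)\leq-\log2$.
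\end{proof}

\begin{remark}
By the results of \cite{He} and \cite{Bl2} quoted in the introduction, this domain has no positive Diederich--Forn\ae ss exponent. We do not claim that its boundary is continuous.
\end{remark}

\section{Extension to simply connected slices}\label{slices}

In Section \ref{local}, a ray was used to select a branch of a power function. Simple connectivity also selects branches. In this section $B\subset\C^{n-1}$ is a bounded domain, and $\Omega\subset B\times\C$ is a bounded pseudoconvex domain. We assume that for every $z\in B$ the slice
\[\Omega_z=\{w:(z,w)\in\Omega\}\]
is connected, is simply connected, and contains $0$.

A point of a slice may be far from $0$ in the hyperbolic metric because it lies behind a narrow passage. To detect such passages we use two points of the complement and lift to a universal cover, as in the proof of Picard's theorem.

\begin{lemma}\label{family}
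There is a plurisubharmonic function $u:\Omega\to[-1,0)$ with the following property. For each compact set $B_0\subset B$ and each $\epsilon>0$, the hyperbolic distance in $\Omega_z$ from $0$ to $w$ is bounded on $\{(z,w)\in\Omega:z\in B_0,\ u(z,w)\leq-\epsilon\}$.
\end{lemma}

\begin{proof}
Let $E_z$ be the complement of $\Omega_z$ in the Riemann sphere, and let $K_z=\{1/a:a\in E_z\}$. The sets $K_z$ are compact and locally uniformly bounded, and they contain a fixed neighborhood of $0$. Their union over $z$ is closed in $B\times\C$ and has locally pseudoconvex complement.

For $b,b'\in K_z$, let $\ell(w;b,b')$ be the branch on $\Omega_z$ of
\[\log\frac{1-bw}{1-b'w}\]
that vanishes at $w=0$. The quotient equals $1$ only if $w=0$ or $b=b'$, and in both cases $\ell=0$. Thus $\ell$ takes values in
\[Y=\C\setminus\{2\pi ik:k\in\mathbb Z,\ k\neq0\}.\]
Fix a holomorphic universal covering $(\Delta,0)\to(Y,0)$. Let $\tilde\ell$ be the lift of $\ell(\cdot;b,b')$ that vanishes at $w=0$, and define
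\[u(z,w)=\max_{b,b'\in K_z}|\tilde\ell(w;b,b')|^2-1.\]

Fix $(z^0,w^0)\in\Omega$ and a simply connected domain $D\Subset\Omega_{z^0}$ containing $0$ and $w^0$. Put $O=\{b:1-bw\neq0\text{ on }\overline D\}$. This open set contains $K_z$ for all $z$ near $z^0$. The same construction defines $\tilde\ell$ as a holomorphic map $D\times O\times O\to\Delta$, independent of $z$. In particular, the maximum is attained and $u<0$. We apply Lemma \ref{max} with a large disc $W$, first in $b$ with parameters $(z,w,b')$, and then in $b'$. It follows that $u$ is plurisubharmonic.

Now let $z\in B_0$ and $u(z,w)\leq-\epsilon$. All constants below depend only on $\Omega$, $B_0$ and $\epsilon$. The numbers $\ell(w;b,b')$, for $b,b'\in K_z$, lie in a fixed compact set $Y_0\subset Y$. The function $\Lambda(a)=\ell(w;1/a,0)$ is a continuous logarithm of $(a-w)/a$ on $E_z$, and
\[\Lambda(a)\in Y_0,\qquad\Lambda(a)-\Lambda(a')\in Y_0\qquad(a,a'\in E_z).\]
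The set $E_z$ is bounded away from $0$. Since $\Lambda$ is bounded, $E_z$ is also bounded away from $w$. Hence the logarithmic derivative of $(a-w)/a$ is uniformly bounded on a fixed neighborhood of $E_z$.

For small $s>0$ and $a,a'\in E_z$ with $|a-a'|<4s$, the difference $\Lambda(a)-\Lambda(a')$ is therefore within $Cs$ of some $2\pi ik$. As $Y_0$ is compact in $Y$, we can fix $s$ so small that necessarily $k=0$. On each disc of radius $2s$ centered at a finite point of $E_z$, take the branch of the logarithm that agrees with $\Lambda$ at the center. These branches agree on overlaps. So $(a-w)/a$ has a continuous logarithm on the closed $s$-neighborhood of $E_z$.

By Eilenberg's theorem \cite{Ei}, a compact subset of the sphere on which $(a-w)/a$ has a continuous logarithm does not separate $0$ from $w$. Thus a path joins $0$ to $w$ in $\Omega_z$ at distance greater than $s$ from $E_z$. Consider the squares of a grid of mesh $s/10$ that meet this path. Their number is uniformly bounded because $\Omega$ is bounded, and the hyperbolic density of $\Omega_z$ on them is at most $C/s$. This bounds the hyperbolic distance.
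\end{proof}

Recall that a bounded domain is \emph{taut} if every locally uniform limit of holomorphic discs in it lies either in the domain or in its boundary.

\begin{theorem}\label{taut}
Let $\Omega$ be as above and assume that $B$ is hyperconvex. Then $\Omega$ is hyperconvex if and only if it is taut.
\end{theorem}

\begin{proof}
Every bounded hyperconvex domain is taut \cite{KR}. Conversely, assume that $\Omega$ is taut. Let $\rho_B$ be a bounded exhaustion function of $B$, and put $\rho(z,w)=\max(u(z,w),\rho_B(z))$, with $u$ from Lemma \ref{family}.

Suppose that $(z_k,w_k)\to(z,w)\in\partial\Omega$ while $\rho(z_k,w_k)\leq-\epsilon$. Then $z\in B$. By Lemma \ref{family}, there are Riemann maps $f_k:\Delta\to\Omega_{z_k}$ with $f_k(0)=0$ and $f_k(\zeta_k)=w_k$, where $\sup_k|\zeta_k|<1$. A subsequence of the discs $(z_k,f_k)$ converges to a disc passing through both $(z,0)\in\Omega$ and $(z,w)\in\partial\Omega$. This contradicts tautness. Hence $\rho$ tends to $0$ at $\partial\Omega$.
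\end{proof}

\end{document}
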